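\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\theenumi}{$(\roman{enumi})$}
\renewcommand{\labelenumi}{\theenumi}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
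\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\varepsilon}

\title{Word maps and regular elements in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the image of a non-trivial word map on a simple algebraic group contains every regular semisimple element once the rank is large in terms of the word. If the word is not a proper power, then its image in $\SL_n$ over a large field, such as $\CC$, $\R$ or $\Q_p$, contains every matrix whose eigenspaces have dimension at most $n/N$, where $N$ depends only on the word. It follows that, for each $n\geq N$, such a word has geometrically integral generic fiber on $\SL_n$ and equidistributes on $\SL_n(\F_q)$ as $q$ grows.
\end{abstract}

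\tableofcontents

\section{Introduction}

An element $w$ of the free group $F$ on $x_1,\dotsc,x_d$ determines a word map
\[
w\colon G^d\to G
\]
on every group $G$. When $w\neq 1$ and $G$ is a connected semisimple algebraic group, a theorem of Borel \cite{Borel} says that this map is dominant. Over an algebraically closed field, the equation $w=g$ can therefore be solved for a general element $g$. Borel's theorem does not decide the equation for any particular $g$, and it is natural to ask whether ``general'' can be given its usual meaning: Is every regular semisimple element of $G$ a value of $w$?

This is a basic case of the surjectivity problem for word maps, which is surveyed in \cite{KKP,GKP2}. The answer is yes for $\SL_2$, because the trace of $w$ is a non-constant function and so takes every value (see Bandman and Zarhin \cite{BZ}). Gordeev, Kunyavskii, and Plotkin \cite{GKP1,GKP2} used products of copies of $\SL_2$ to obtain the same answer for all simple groups outside the types $A_m$ ($m\geq 2$), $D_m$ ($m$ odd), and $E_6$. For these types the question has remained open. In the case of $\SL_n$, one has to prescribe the $n-1$ coefficients of a characteristic polynomial at the same time, and a dominant map to $\A^{n-1}$ may well miss a subset of codimension two.

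In this paper we answer the question for every word, in all ranks beyond a bound that depends on the word. For $\SL_n$ we reach many elements that are not regular, and the field does not have to be algebraically closed.

Following Pop \cite{Pop}, a field $K$ is \emph{large} if every $K$-variety with a point over $K((\tau))$ has a point over $K$. Large fields are infinite. Examples include algebraically closed fields, real closed fields, fields that are complete for a non-trivial absolute value, and pseudo algebraically closed fields. For a matrix $g$, let $e(g)$ be the largest dimension of an eigenspace of $g$ over the algebraic closure. Equivalently, $e(g)$ is the least number of vectors that generate $K^n$ under $g$. The matrices with $e(g)=1$ are called cyclic, or regular.

\begin{theorem}\label{thmMain}
Let $w\in F$ be non-trivial and not a proper power. There is an integer $N=N(w)$ with the following properties:
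\begin{enumerate}
\item\label{itemValues} Let $K$ be a large field and let $g\in\SL_n(K)$ satisfy $e(g)\leq n/N$. Then $g=w(y)$ for some $y\in\SL_n(K)^d$ at which the differential of $w$ is surjective.
\item\label{itemCodim} Over an algebraically closed field, the complement of the image of $w$ has codimension at least $(n/N)^2-1$ in $\SL_n$.
\item\label{itemFiber} Over any field, and for every $n\geq N$, the generic fiber of $w\colon\SL_n^d\to\SL_n$ is geometrically integral.
\item\label{itemFinite} Fix $n\geq N$. For all sufficiently large prime powers $q$, every $g\in\SL_n(\F_q)$ with $e(g)\leq n/N$ is a value of $w$ on $\SL_n(\F_q)$. The distribution of $w$ on $\SL_n(\F_q)$ is within $O(q^{-1/2})$ of the uniform distribution in the $L^1$-norm.
\item\label{itemSimple} Let $G$ be a simple algebraic group of rank at least $N$ over an algebraically closed field. For every $b\geq 1$, every regular semisimple element of $G$ is a value of $w^b$.
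\end{enumerate}
\end{theorem}

Every non-trivial word has the form $w^b$, so \ref{itemSimple} applies to all non-trivial words. There is no restriction on the characteristic. The theorem has two limits: it says nothing in ranks below $N(w)$, so the question remains open for a fixed group such as $\SL_3$ or $E_6$, and it does not assert that $w$ is surjective.

Earlier results in this direction restrict the word or settle for an approximate solution. Elkasapy and Thom \cite{ET} proved that a word outside the second derived subgroup of $F$ is surjective on $\mathrm{SU}(n)$ for infinitely many $n$. Schneider and Thom \cite{ST} proved that the image of any non-trivial word in a classical group of large rank is nearly dense in the normalized rank metric. Over $\R$ and other infinite fields, Hui, Larsen, and Shalev \cite{HLS} express elements as products of several word values. Larsen, Shalev, and Tiep \cite{LST} related equidistribution to the irreducibility of the generic fiber and established both for a product of two non-trivial words in disjoint variables. Equidistribution for a single word on $\SL_2$ was studied by Bandman and Kunyavskii \cite{BK}.

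\subsection{Word maps and finite covers}

An equation in which some variable occurs only once is easy to solve. Our aim is to produce such a variable in a limit. Let $\rho$ be a representation of $F$, and replace $\rho(x_1)$ by $Z\rho(x_1)$. The value of $w$ becomes
\[
\Bigl(\prod_{j=1}^k \rho(a_j)Z^{\pm1}\rho(a_j)^{-1}\Bigr)\rho(w),
\]
with one factor for each occurrence of $x_1^{\pm1}$. Here the $a_j$ are prefixes of $w$, and we may assume that $a_1=1$. We would like a family $\rho_\tau$ for which $\rho_\tau(w)$ is constant, while all of the factors with $j\geq2$ tend to the identity as $\tau\to0$.

Take a finite cover of the wedge of $d$ circles and give each edge an integer weight. This defines a representation $\rho_\tau$ by monomial matrices whose entries are powers of $\tau$. Call a closed lift of a smallest possible power of $w$ an \emph{elevation}. If every elevation has total weight zero, then adding up weights assigns a height to each point of each elevation. Several strands pass over any given edge, and only the highest or the lowest of them contributes to the limit. We therefore need each elevation to be lowest over one edge, and highest over the edges that lie one period before and after it.

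We construct such weights in Section \ref{secCovers}. We pass to a cyclic cover in which each elevation is wound around itself many times and the number of elevations stays the same. This leaves room to adjust the heights slowly, one elevation at a time. The pattern of heights is akin to the good stackings of Louder and Wilton \cite{LW}. Our use of Marshall Hall's theorem to separate elevations in homology follows Wise \cite{Wise}. Monomial matrices and the cohomology of finite covers were applied to word maps in \cite{ST}.

\subsection{Word maps and conjugacy classes}

Let $V_0$ be the space of the representation $\rho_\tau$ and let $W_0=\rho_\tau(w)$. We add an arbitrary representation $V'$, on which $w$ acts by a matrix $W'$, and we use $Z$ to couple the two summands. In the limit we obtain all of the matrices
\[
\begin{pmatrix}1&B\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\C&1\end{pmatrix}
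\begin{pmatrix}1&B'\\0&1\end{pmatrix}
\begin{pmatrix}W_0&0\\0&W'\end{pmatrix},
\]
where $B$, $B'$, and $C$ are supported on a certain subspace $P\subseteq V_0$.

Suppose for simplicity that $C$ has rank one. The characteristic polynomial is then an affine function of $(B,B')$, and it can be prescribed by linear algebra, as in the pole assignment problem of control theory \cite{Wonham}. The resulting solution is a smooth point of the limiting equation. Hensel's lemma moves it away from $\tau=0$, where it becomes a value of $w$. We carry this out in Section \ref{secClasses}, first for cyclic matrices, then for matrices with small eigenspaces, and finally inside a Levi subgroup of a spin group.

\section{Finite covers and monomial representations}\label{secCovers}

The goal of this section is to construct the representations $\rho_\tau$ and to compute the limit of the word map along them.

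\begin{convention}
From now on $w$ is non-trivial and not a proper power. An automorphism of $F$ changes the word map by an automorphism of the variety $G^d$. We may therefore assume that $w$ is cyclically reduced and that its first letter is $x_1$. We write $|w|$ for its length.
\end{convention}

Let $x_1^{\sigma_1},\dotsc,x_1^{\sigma_k}$, with $\sigma_j=\pm1$, be the occurrences of $x_1^{\pm1}$ in $w$ from left to right. Let $a_j$ be the prefix of $w$ that ends just before the $j$th occurrence if $\sigma_j=1$, and just after it if $\sigma_j=-1$. Thus $a_1=1$ and $\sigma_1=1$. For a homomorphism $\rho\colon F\to G$ and an element $Z\in G$, we have
\begin{equation}\label{eqSubstitution}
w\bigl(Z\rho(x_1),\rho(x_2),\dotsc,\rho(x_d)\bigr)=Z\Bigl(\prod_{j=2}^k\rho(a_j)Z^{\sigma_j}\rho(a_j)^{-1}\Bigr)\rho(w).
\end{equation}
Set
\[
A^-=\{a_j\mid 2\leq j\leq k\},\qquad A^+=\{a_jw,\ a_jw^{-1}\mid 2\leq j\leq k\}.
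\]

\subsection{Elevations and cocycles}

Let $\mathcal A$ be the axis of $w$ in the Cayley tree of $F$. We will use the standard facts that the centralizer of $w$ is $\langle w\rangle$ and that $w$ is not conjugate to $w^{-1}$.

\begin{lemma}\label{lemAxes}
If $\mathcal A\cap a^{-1}\mathcal A$ contains a segment of length $|w|$, then $a\in\langle w\rangle$. Moreover, the subsets $\langle w\rangle$, $\langle w\rangle A^-$, and $\langle w\rangle A^+$ of $F$ are pairwise disjoint.
\end{lemma}

\begin{proof}
One endpoint of the segment is carried to the other by one of $w^{\pm1}$, and also by one of $a^{-1}w^{\pm1}a$. The action on the tree is free, so $a^{-1}wa=w^{\pm1}$. Hence $a\in\langle w\rangle$.

For $j\geq2$ the prefix $a_j$ is non-empty. It is not all of $w$, because $w$ does not end in $x_1^{-1}$. Thus neither $A^-$ nor $A^+$ meets $\langle w\rangle$. Let $E$ be the edge from $1$ to $x_1$. By construction, $E\subseteq a_i^{-1}\mathcal A$ for all $i$. If $\langle w\rangle a_j=\langle w\rangle a_iw^{\pm1}$, then the line $a_j^{-1}\mathcal A=w^{\mp1}a_i^{-1}\mathcal A$ contains both $E$ and $w^{\mp1}E$. So does $\mathcal A$. The first part gives $a_j\in\langle w\rangle$, and hence $j=1$.
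\end{proof}

\begin{definition}
A \emph{cocycle} on a left $F$-set $\Omega$ is a function $\theta\colon F\times\Omega\to\Z$ such that
\[
\theta(ab,u)=\theta(a,bu)+\theta(b,u).
\]
The Schreier graph of $\Omega$ has an edge from $u$ to $x_iu$ for each $u$ and $i$. The values $\theta(x_i,u)$ are the weights of these edges, and they can be chosen freely. The integer $\theta(a,u)$ is the signed sum of the weights along the path that starts at $u$ and reads $a$ from right to left.
\end{definition}

If $w$ has order $R$ in a finite quotient $\Omega_0$ of $F$, then we write $\theta^\sharp(u)=\theta(w^R,u)$ for $u\in\Omega_0$. This is the total weight of the elevation through $u$, and it only depends on the $\langle w\rangle$-orbit of $u$.

\begin{lemma}\label{lemQuotient}
There is a finite quotient $\Omega_0=F/\Delta$ with the following properties:
\begin{enumerate}
\item There is a cocycle $\ph$ on $\Omega_0$ such that $|\ph^\sharp|$ is nowhere zero and takes distinct values on distinct $\langle w\rangle$-orbits.
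\item For each $u\in\Omega_0$ there is a cocycle $\theta_u$ such that $\theta_u^\sharp(u)=0$, and such that $\theta_u^\sharp(au)/\ph^\sharp(au)$ is positive for $a\in A^-$ and negative for $a\in A^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_0=1,b_1,\dotsc,b_f$ represent the distinct cosets $\langle w\rangle a$ with $a\in\{1\}\cup A^-\cup A^+$. By Lemma \ref{lemAxes}, the axes of the elements $b_i^{-1}wb_i$ have pairwise bounded intersections. By ping-pong, for large $c$ the elements $b_i^{-1}w^cb_i$ freely generate a subgroup of $F$. Marshall Hall's theorem \cite{Hall} says that this subgroup is a free factor of a finite index subgroup $F_1\leq F$. In particular, these elements are linearly independent in $H_1(F_1;\Q)$.

Let $w_i$ be the suffix of $w$ of length $i$, for $0\leq i<|w|$. Since $w$ is cyclically reduced, the circle labelled by $w$ can be completed to a Schreier graph on the same vertices. This gives an action of $F$ on the set $\Z/|w|$ with $w\cdot0=0$ and $w_i\cdot0=i$. Let $\Delta$ be a normal subgroup of finite index in $F$ that lies in $F_1$ and acts trivially on this set. Let $R$ be the order of $w$ in $\Omega_0=F/\Delta$.

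$(i)$: The closed path that reads $w^R$ from $u$ visits the vertices $w_iw^au$, for $0\leq i<|w|$ and $0\leq a<R$. These are distinct, because there is an $F$-map $\Omega_0\to\Z/|w|$ sending $u$ to $0$, and $w$ has order $R$. The path does not backtrack, so it is an embedded circle. Let $z_u\neq0$ be the corresponding $1$-chain. Suppose that $z_{u'}=\pm z_u$. Then $u'=w_iw^au$ for some $i$ and $a$, and the two paths go around the same circle. The sign cannot be negative, since $w^{-1}$ is not a cyclic shift of $w$. So $w$ is equal to its cyclic shift by $i$ letters, which forces $i=0$. Thus $z_{u'}\neq\pm z_u$ for $u$ and $u'$ in distinct orbits. As $\ph^\sharp(u)$ is the value of the edge weights on $z_u$, any choice of weights outside finitely many hyperplanes will do.

$(ii)$: The elements $c_i=b_i^{-1}w^Rb_i$ lie in $\Delta$. They are linearly independent in $H_1(F_1;\Q)$, and hence in $H_1(\Delta;\Q)$. So there is a homomorphism $\alpha\colon\Delta\to\Z$ with $\alpha(c_0)=0$ for which $\alpha(c_1),\dotsc,\alpha(c_f)$ are non-zero and have any prescribed signs. For each $v\in\Omega_0$ choose $\gamma_v\in F$ with $\gamma_vu=v$, taking $\gamma_u=1$. The cocycle
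\[
\theta_u(a,v)=\alpha(\gamma_{av}^{-1}a\gamma_v)
\]
satisfies $\theta_u^\sharp(b_iu)=\theta_u(c_i,u)=\alpha(c_i)$. Both $\theta_u^\sharp(au)$ and $\ph^\sharp(au)$ depend only on the coset $\langle w\rangle a$. By Lemma \ref{lemAxes}, the required signs do not conflict with each other.
\end{proof}

\subsection{The construction of the weights}

The cocycle $\theta_u$ arranges the strands correctly near $u$, but the total weights of the elevations are not zero. We now wind the elevations around a long cyclic cover. There we use $\theta_u$ on one interval and $-\theta_u$ on the next, so that the totals cancel.

\begin{prop}\label{propWeights}
There are a finite $F$-set $\Omega$, a set $\cP$ of representatives for its $\langle w\rangle$-orbits, and two cocycles $\psi$ and $\nu$ on $\Omega$ with the following properties:
\begin{enumerate}
\item All $\langle w\rangle$-orbits have the same size $\ell\geq2$, and $r=|\cP|$ is at least $2$.
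\item Every $a\in F$ acts by an even permutation, and $\sum_{p\in\Omega}\psi(a,p)=\sum_{p\in\Omega}\nu(a,p)=0$.
\item We have $\psi(w,p)=0$ for all $p\in\Omega$.
\item We have $\psi(a_j,p)<0<\psi(a_j,w^{\pm1}p)$ for all $p\in\cP$ and $2\leq j\leq k$.
\item The integers $\nu(w^\ell,p)$, for $p\in\cP$, are non-zero and distinct.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\Omega_0$, $R$, $\ph$, and the $\theta_u$ as in Lemma \ref{lemQuotient}. Let $Q$ be a set of representatives for the $\langle w\rangle$-orbits in $\Omega_0$. Let $D$ be a large integer, and let $M$ be a prime that exceeds $(2D+1)|Q|$ and all values of $|\ph^\sharp|$. In this proof, $O(1)$ denotes a quantity bounded independently of $D$ and $M$.

\emph{The cover:} Let $\Omega_1=\Omega_0\times\Z/M$, with the action
\[
a(u,t)=(au,\ t+\ph(a,u)).
\]
The element $w^R$ acts on $\{u\}\times\Z/M$ by the non-zero translation $\ph^\sharp(u)$. Hence the preimage of each $\langle w\rangle$-orbit of $\Omega_0$ is a single orbit, of size $\ell=RM$.

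\emph{The weights:} Choose $t_q\in\Z/M$, for $q\in Q$, so that the intervals $t_q+[-D,D]$ are disjoint. Write $|t|$ for the distance from $t$ to $0$ in $\Z/M$. Define cocycles on $\Omega_0$, indexed by $t\in\Z/M$, by
\[
\Lambda_t=\sum_{q\in Q}\max(0,D-|t-t_q|)\,\theta_q,\qquad \Theta_t=\Lambda_{t+1}-\Lambda_t.
\]
Each $\Theta_t$ is a combination of the $\theta_q$ with coefficients in $\{0,\pm1\}$. We have $\sum_t\Theta_t=0$, and $\Theta_t\neq\Theta_{t-1}$ for at most $3|Q|$ values of $t$. Let $\eta$ be the cocycle on $\Omega_1$ with
\[
\eta(x_i,(u,t))=\Theta_t(x_i,u).
\]
For fixed $a$ and $u$, the integer $\eta(a,(u,t))$ is a signed sum of values of cocycles $\Theta_{t+c}$ on edges, in which the signs, the edges, and the offsets $c$ depend only on $a$ and $u$. It follows that
\begin{equation}\label{eqEta}
\eta(a,(u,t))=O(1),\qquad \sum_{t\in\Z/M}\eta(a,(u,t))=0,
\end{equation}
and that $\eta(a,(u,t))=\Theta_t(a,u)$ for all but $O(1)$ values of $t$.

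\emph{The heights:} Taking $a=w^R$ in \eqref{eqEta} shows that $\eta(w^\ell,p)=0$ for all $p\in\Omega_1$. Thus there is a unique function $h\colon\Omega_1\to\Z$ such that
\[
h(wp)-h(p)=\eta(w,p),\qquad h(q,t_q)=0\quad\text{for }q\in Q.
\]
We compare $h$ with the function $h_0(u,t)=\Lambda_t^\sharp(u)/\ph^\sharp(u)$. For $p=(u,t)$ we have
\[
h_0(w^Rp)-h_0(p)=\frac{\Lambda^\sharp_{t+\ph^\sharp(u)}(u)-\Lambda_t^\sharp(u)}{\ph^\sharp(u)}.
\]
This is $O(1)$, and it equals $\Theta_t^\sharp(u)$ for all but $O(1)$ values of $t$. The same two statements hold for $h(w^Rp)-h(p)=\eta(w^R,p)$. So the total variation of $h-h_0$ along the $\langle w^R\rangle$-orbit $\{q\}\times\Z/M$ is $O(1)$. Since $h_0(q,t_q)=D\theta_q^\sharp(q)/\ph^\sharp(q)=0$, we get $h-h_0=O(1)$ on $Q\times\Z/M$. Every other point is reached from this set by fewer than $R$ applications of $w$, and each application changes $h$ and $h_0$ by $O(1)$. Therefore $h=h_0+O(1)$ on all of $\Omega_1$.

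\emph{The cocycle $\psi$:} Define
\[
\psi(a,p)=\eta(a,p)+h(p)-h(ap).
\]
This is a cocycle with $\psi(w,p)=0$ and $\sum_p\psi(a,p)=0$. Let $p=(q,t_q)$ and $a\in A^-\cup A^+$. Then $ap=(aq,t_q+O(1))$, and so
\[
\psi(a,p)=-D\,\frac{\theta_q^\sharp(aq)}{\ph^\sharp(aq)}+O(1).
\]
For large $D$, this is negative when $a\in A^-$ and positive when $a\in A^+$. Also $\psi(a_jw^{\pm1},p)=\psi(a_j,w^{\pm1}p)$. Thus $(iii)$ and $(iv)$ hold on $\Omega_1$ with the representatives $(q,t_q)$.

Finally, let $\Omega$ consist of two copies of $\Omega_1$, each with the cocycle $\psi$ and these representatives. Let $\nu(a,(u,t))$ be $\ph(a,u)$ on the first copy and $-\ph(a,u)$ on the second. Then $(i)$ and $(ii)$ hold. The integers in $(v)$ are the $\pm M\ph^\sharp(q)$, which are non-zero and distinct by Lemma \ref{lemQuotient}.
\end{proof}

\subsection{The limit of the word map}

We fix the data of Proposition \ref{propWeights} and put
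\[
n_0=|\Omega|=r\ell,\qquad N=3n_0.
\]

\begin{definition}\label{defRho}
Let $K$ be a field, $e\geq1$, and $s\in K^\times$. Let $V_0$ be the vector space with a basis vector $[p]$ for each point $p$ in the disjoint union of $e$ copies of $\Omega$. Let $P\subseteq V_0$ be spanned by the $e$ copies of $\cP$. For $\tau\neq0$ define
\[
\rho_\tau(a)[p]=s^{\nu(a,p)}\,\tau^{\psi(a,p)}\,[ap].
\]
By Proposition \ref{propWeights}, this is a homomorphism $F\to\SL(V_0)$, and $W_0=\rho_\tau(w)$ does not depend on $\tau$.
\end{definition}

Let $V'$ be another finite dimensional vector space and let $V=V_0\oplus V'$. For $B\colon V'\to V_0$ and $C\colon V_0\to V'$, write
\[
U^+(B)=\begin{pmatrix}1&B\\0&1\end{pmatrix},\qquad U^-(C)=\begin{pmatrix}1&0\\C&1\end{pmatrix}.
\]
We regard $\Hom(P,V')$ as the space of maps $V_0\to V'$ that vanish on $W_0^aP$ for $0<a<\ell$.

\begin{prop}\label{propLimit}
Let $G$ be a linear algebraic group containing $\SL(V)$, and let $y=(y_1,\dotsc,y_d)$ range over a variety of $d$-tuples in $G$ that commute with $\SL(V_0)$. Let
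\[
Z=U^+(B_1)U^-(C)U^+(B_2),
\]
where $C\in\Hom(P,V')$ and $B_1,B_2\in\Hom(V',W_0P+W_0^{-1}P)$. Then
\[
w\bigl(Z\rho_\tau(x_1)y_1,\ \rho_\tau(x_2)y_2,\ \dotsc,\ \rho_\tau(x_d)y_d\bigr),
\]
viewed as a function of $(\tau,y,B_1,C,B_2)$, extends to a morphism across $\tau=0$. Its value at $\tau=0$ is $ZW_0\,w(y)$.
\end{prop}

\begin{proof}
Apply \eqref{eqSubstitution} to the homomorphism $a\mapsto a(y)\rho_\tau(a)$. It suffices to show that, for $j\geq2$, the matrix
\[
\rho_\tau(a_j)Z\rho_\tau(a_j)^{-1}=U^+\bigl(\rho_\tau(a_j)B_1\bigr)\,U^-\bigl(C\rho_\tau(a_j)^{-1}\bigr)\,U^+\bigl(\rho_\tau(a_j)B_2\bigr)
\]
is polynomial in $\tau$ and equal to the identity at $\tau=0$. The exponents of $\tau$ that occur in $\rho_\tau(a_j)B_i$ are the $\psi(a_j,w^{\pm1}p)$ with $p\in\cP$. Those that occur in $C\rho_\tau(a_j)^{-1}$ are the $-\psi(a_j,p)$ with $p\in\cP$. All of them are positive by Proposition \ref{propWeights}.
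\end{proof}

It is convenient to conjugate the limit into a form that only involves $P$. For $B,B'\in\Hom(V',P)$, $C\in\Hom(P,V')$, and $W'\in\GL(V')$, put
\[
T(B,C,B',W')=U^+(B)\,U^-(C)\,U^+(B')\,(W_0\oplus W').
\]
Form $Z$ from $C$ and the maps $B_1=W_0^{-1}B'W'$ and $B_2=W_0B(W')^{-1}$. Moving the outer factors past $W_0\oplus W'$ gives
\begin{equation}\label{eqConjugate}
T(B,C,B',W')=U^+(B-B_1)\,Z\,(W_0\oplus W')\,U^+(B-B_1)^{-1}.
\end{equation}

\begin{cor}\label{corLifting}
Let $K$ be large, and consider the morphism
\begin{align*}
\Psi\colon \cS=\GL(V)\times\Hom(V',P)\times\Hom(P,V')\times\Hom(V',P)\times\SL(V')^d&\to\SL(V),\\
(h,B,C,B',y)&\mapsto h\,T(B,C,B',w(y))\,h^{-1}.
\end{align*}
Suppose that $g$ is the image of a $K$-point at which the differential of $\Psi$ is surjective. Then $g$ is the image under $w$ of a $K$-point of $\SL(V)^d$ at which the differential of $w$ is surjective.
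\end{cor}

\begin{proof}
The word map commutes with conjugation by $\GL(V)$. By Proposition \ref{propLimit} and \eqref{eqConjugate}, there is a morphism $\A^1\times\cS\to\SL(V)$, which we write as $(\tau,x)\mapsto\Psi_\tau(x)$, such that $\Psi_0=\Psi$ and such that its restriction to $\tau\neq0$ factors through $w\colon\SL(V)^d\to\SL(V)$. The variety $\cS$ is smooth. By Hensel's lemma, the given point lifts to a point $x\in\cS(K[[\tau]])$ with $\Psi_\tau(x)=g$, and the differential of $\Psi_\tau$ at $x$ is still surjective. Hence the $K$-variety
\[
\{y\in\SL(V)^d\mid w(y)=g\text{ and the differential of $w$ at $y$ is surjective}\}
\]
has a point over $K((\tau))$. Since $K$ is large, it has a point over $K$.
\end{proof}

\section{Conjugacy classes and word values for simple groups}\label{secClasses}

In this section we find the required conjugacy classes among the matrices $T(B,C,B',W')$, and we then deduce Theorem \ref{thmMain}. We write $\chi_g(z)=\det(z-g)$.

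\subsection{Cyclic matrices}

Take $e=1$ in Definition \ref{defRho}. For $p\in\cP$ we have $W_0^\ell[p]=\mu_p[p]$, where $\mu_p=s^{\nu(w^\ell,p)}$. Let $\xi$ be the linear form on $V$ that equals $1$ on $[p]$ for $p\in\cP$, and that vanishes on the other basis vectors of $V_0$ and on $V'$.

\begin{lemma}\label{lemCharPoly}
Suppose that the $\mu_p$ are distinct, that $n'=\dim V'$ is at least $\ell$, and that $v\in V'$ is a cyclic vector for $W'$. Let $C=v\otimes\xi$. Then
\[
(B,B')\mapsto\chi_{T(B,C,B',W')}
\]
is an affine map onto the space of monic polynomials of degree $n=\dim V$ with the same constant term as $\chi_{W_0}\chi_{W'}$. If this characteristic polynomial is coprime to $\chi_{W_0}\chi_{W'}$, then $T(B,C,B',W')$ is cyclic.
\end{lemma}

\begin{proof}
The matrix $T=T(B,C,B',W')$ is conjugate to $(1+v\otimes\xi)J$, where
\[
J=U^+(B')(W_0\oplus W')U^+(B)=\begin{pmatrix}W_0&E\\0&W'\end{pmatrix},\qquad E=W_0B+B'W'.
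\]
This is a rank one perturbation of $J$. So an eigenvalue of $T$ that is not an eigenvalue of $J$ has a one dimensional eigenspace, which proves the last assertion.

Since $\xi(v)=0$, we have $\xi J(z-J)^{-1}v=z\,\xi(z-J)^{-1}v$. The determinant formula for a rank one perturbation now gives
\[
\chi_T(z)=\chi_{W_0}(z)\chi_{W'}(z)-z\,\xi\adj(z-W_0)\,E\,\adj(z-W')\,v.
\]
This is affine in $(B,B')$, and $E$ ranges over all of $\Hom(V',P\oplus W_0P)$. For $E=f\otimes\beta$, with $f\in P\oplus W_0P$ and $\beta$ a linear form on $V'$, the term being subtracted is
\[
z\cdot\bigl(\xi\adj(z-W_0)f\bigr)\cdot\bigl(\beta\adj(z-W')v\bigr).
\]
Because $v$ is cyclic, the last factor is an arbitrary polynomial of degree less than $n'$. For the middle factor, we have $\chi_{W_0}=\prod_{p\in\cP}(z^\ell-\mu_p)$ and
\[
\xi(z-W_0)^{-1}[p]=\frac{z^{\ell-1}}{z^\ell-\mu_p},\qquad \xi(z-W_0)^{-1}W_0[p]=\frac{\mu_p}{z^\ell-\mu_p}.
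\]
The $\mu_p$ are distinct, so the polynomials $\chi_{W_0}/(z^\ell-\mu_p)$ have the same span as $1,z^\ell,\dotsc,z^{(r-1)\ell}$. The middle factor can therefore be any of $1,z^\ell,\dotsc,z^{(r-1)\ell}$, and $z^{r\ell-1}$. As $n'\geq\ell$, the products span $z,z^2,\dotsc,z^{n-1}$.
\end{proof}

\begin{prop}\label{propCyclic}
Let $K$ be large and $n\geq2n_0$. Every cyclic matrix $g\in\SL_n(K)$ is the image under $w$ of a $K$-point at which the differential of $w$ is surjective.
\end{prop}

\begin{proof}
By Proposition \ref{propWeights}$(v)$, we can choose $s$ so that the $\mu_p$ are distinct and $\chi_{W_0}$ is coprime to $\chi_g$. Let $\dim V'=n-n_0$. The word map on $\SL(V')$ is dominant, and $K$-points are dense in $\SL(V')^d$. So there is a $K$-point $y$ such that $W'=w(y)$ has distinct eigenvalues, none of which is an eigenvalue of $g$. By Lemma \ref{lemCharPoly}, some $T=T(B,C,B',W')$ is cyclic with $\chi_T=\chi_g$. Thus $g=hTh^{-1}$ for some $h\in\GL_n(K)$.

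Consider the differential of $\Psi$ at $(h,B,C,B',y)$. The centralizer of a cyclic matrix in $\End(V)$ has dimension $n$. Varying $h$ therefore gives a space of tangent vectors of dimension $n^2-n$, on which the differential of the characteristic polynomial vanishes. By Lemma \ref{lemCharPoly}, varying $B$ and $B'$ moves the characteristic polynomial in $n-1$ independent directions. So the differential has rank $n^2-1$, and Corollary \ref{corLifting} applies.
\end{proof}

\subsection{Matrices with small eigenspaces}

We now know that $W'$ can be any cyclic matrix of determinant one and of large enough size. This allows us to start from $g$ and work backwards. The factorization that we need is a matter of linear algebra, and it is proved in Appendix \ref{appendix}.

\begin{prop}\label{propSmall}
Let $K$ be large and let $g\in\SL_n(K)$ satisfy $n\geq3n_0\,e(g)$. Then $g$ is the image under $w$ of a $K$-point at which the differential of $w$ is surjective.
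\end{prop}

\begin{proof}
Put $e=e(g)$ and $V=K^n$, and apply Proposition \ref{propFactor} with $\kappa=er$. We obtain a subspace $P$ that generates $V$ under $g$, such that the sum of the spaces $P_a=g^aP$ for $0\leq a<2\ell$ is direct. We also obtain a decomposition $V=V_0\oplus V'$ with $V_0=P_0\oplus\dotsb\oplus P_{\ell-1}$, and a factorization
\[
g=T(B,C,B',W')
\]
with $W'$ cyclic. If $v_1,\dotsc,v_\kappa$ is a basis of $P$, then the operator $W_0$ of that proposition permutes the basis $g^av_i$ of $V_0$ in $er$ cycles of length $\ell$. So we may identify $(V_0,P,W_0)$ with the data of Definition \ref{defRho} for $s=1$. Then $\det W'=1$ and $\dim V'=n-en_0\geq2n_0$. By Proposition \ref{propCyclic}, $W'=w(y)$ for a $K$-point $y\in\SL(V')^d$ at which the differential of $w$ is surjective.

By Corollary \ref{corLifting}, it remains to show that the differential of $\Psi$ at $(1,B,C,B',y)$ is surjective. Let $X\in\End(V)$ satisfy $\tr(X\dot gg^{-1})=0$ for every tangent vector $\dot g$ in the image. The trace form on $\End(V)$ is non-degenerate, so it is enough to prove that $X$ is a scalar.

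Varying $h$ shows that $X$ commutes with $g$. In particular, we also have $\tr(Xg^{-1}\dot g)=0$. When $B$ varies, $\dot gg^{-1}$ runs through $\Hom(V',P_0)$. When $B'$ varies, $g^{-1}\dot g$ runs through $\Hom(V',W_0^{-1}P)=\Hom(V',P_{\ell-1})$. It follows that
\[
XP\subseteq V_0\qquad\text{and}\qquad g^{\ell-1}XP=XP_{\ell-1}\subseteq V_0.
\]
The sum of $P_0,\dotsc,P_{2\ell-2}$ is direct, so these inclusions force $XP\subseteq P$. Hence $X$ preserves every $P_a$, and also $V_0$. When $y$ varies, $g^{-1}\dot g$ runs through the endomorphisms of $V'$ of trace zero. So $X$ acts on $V/V_0$ by a scalar $\lambda$. We conclude that
\[
(X-\lambda)P_\ell\subseteq V_0\cap P_\ell=0.
\]
Since $P_\ell$ generates $V$ under $g$, we get $X=\lambda$.
\end{proof}

\subsection{Regular semisimple elements in spin groups}

A group of type $D_m$ contains $\SL_m$, whose rank is too small by one. We supply the missing parameter by letting $y$ range over a product of two smaller spin groups.

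\begin{prop}\label{propSpin}
Let $G$ be the simply connected group of type $D_m$ over an algebraically closed field $K$, with $m\geq3n_0$. Every regular semisimple element $t\in G$ is a value of $w$.
\end{prop}

\begin{proof}
Let $\sT$ be the maximal torus containing $t$, with roots $\pm\e_a\pm\e_b$. The roots $\e_a-\e_b$ give a subgroup $\SL_m$ and a Levi subgroup $L=\SL_m\cdot\sT$. Let $\pi\colon L\to\GL(V)$ be the representation with weights $\e_1,\dotsc,\e_m$, which identifies $\SL_m$ with $\SL(V)$. The fundamental weight $\omega=(\e_1+\dotsb+\e_m)/2$ extends to a character of $L$ with kernel $\SL_m$, and $\det\pi(x)=\omega(x)^2$. In particular, an element $x\in L$ is determined by $\pi(x)$ and $\omega(x)$.

\emph{The choice of $y$:} Split $\{1,\dotsc,m\}$ into sets $I_0$, $I_1$, $I_2$ with $|I_0|=n_0$ and $|I_1|,|I_2|\geq2$. Let $V_0$ be the sum of the weight spaces indexed by $I_0$, and let $V'$ be the sum of the others. We use Definition \ref{defRho} on $V_0$, with $e=1$ and with $s$ chosen so that the $\mu_p$ are distinct. For $i=1,2$, let $G_i$ be the semisimple subgroup with roots $\pm\e_a\pm\e_b$ for $a,b\in I_i$, and let $\sT_i\leq\sT$ be its maximal torus. The groups $\SL(V_0)$, $G_1$, and $G_2$ commute with each other, and $\sT_1\sT_2$ acts trivially on $V_0$.

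By Borel's theorem and generic flatness, $w\colon G_i^d\to G_i$ is flat and surjective over a dense open subset that is stable under conjugation. This subset meets $\sT_i$ in a dense open set $\cO_i$. Let $\cO\subseteq\cO_1\times\cO_2$ consist of the pairs whose product has distinct eigenvalues on $V'$.

We claim that $\omega$ maps $\cO$ onto $K^\times$. Let $S$ be the identity component of the kernel of $\omega$ on $\sT_1\times\sT_2$. Since $\omega$ is non-trivial on both factors, $S$ projects onto each of them. For distinct $a,b\in I_1\cup I_2$, the character $\e_a-\e_b$ is not proportional to $\omega$ on $\sT_1\times\sT_2$, so it is non-trivial on $S$. Thus every coset of $S$ meets $\cO$, which proves the claim.

The preimage of $\cO$ in $(G_1\times G_2)^d$ therefore contains a point $y_0$ with $\omega(w(y_0))=\omega(t)$. Let $Y$ be an irreducible component of the preimage that passes through $y_0$. By flatness, $Y$ dominates $\cO$, so $\omega\circ w$ is not constant on $Y$.

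\emph{The limit:} Let $v\in V'$ have a non-zero component in each weight space, and let $C=v\otimes\xi$. For all $y\in Y$, the vector $v$ is cyclic for $W'=\pi(w(y))|_{V'}$. Put $\cS=Y\times\Hom(V',P)^2$. Given $(y,B,B')\in\cS$, form $Z\in\SL(V)$ as in \eqref{eqConjugate}. Proposition \ref{propLimit} provides a morphism
\[
\Phi\colon\A^1\times\cS\to G
\]
whose values at $\tau\neq0$ are values of $w$. At $\tau=0$ the value is $ZW_0\,w(y)\in L$. Its image under $\pi$ is conjugate to $T(B,C,B',W')$, and its image under $\omega$ is $\omega(w(y))$.

By Lemma \ref{lemCharPoly}, we can choose $B$ and $B'$ so that $\pi(\Phi(0,y_0,B,B'))$ has the same characteristic polynomial as $\pi(t)$. The eigenvalues of $\pi(t)$ are distinct, so the two matrices are conjugate under $\SL(V)$. The values of $\omega$ agree as well. Hence $\Phi(0,y_0,B,B')$ is conjugate to $t$.

\emph{Leaving the limit:} The $m$ fundamental characters of $G$ separate the semisimple conjugacy classes \cite{Steinberg}. Since $t$ is regular, its conjugacy class is the set on which these characters take the same values as on $t$. Let $X\subseteq\A^1\times\cS$ be the preimage of this class. It is non-empty and defined by $m$ equations, so $\dim X\geq\dim\cS+1-m$.

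On the part of $X$ where $\tau=0$, the eigenvalues of $\pi\circ\Phi$ lie among the $\e_a(t)^{\pm1}$, as one sees in the vector representation of $G$. So only finitely many characteristic polynomials occur. Each of them determines $\omega(w(y))^2$, and thereby confines $y$ to a proper closed subset of $Y$. Given $y$, it confines $(B,B')$ to an affine subspace of codimension $m-1$, by Lemma \ref{lemCharPoly}. This part of $X$ thus has dimension at most $\dim\cS-m$. Consequently $X$ contains a point with $\tau\neq0$.
\end{proof}

\subsection{Properties of the word map}

We can now assemble the proof of the main theorem, with $N=3n_0$.

\begin{proof}[Proof of Theorem \ref{thmMain}]
\ref{itemValues}: This is Proposition \ref{propSmall}.

\ref{itemCodim}: Let $e$ be the least integer greater than $n/N$. By \ref{itemValues}, an element outside the image is the sum of a scalar and a matrix of corank at least $e$. Such sums form a set of dimension at most $n^2-e^2+1$. This set is stable under scaling, so it meets $\SL_n$ in dimension at most $n^2-e^2$.

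\ref{itemFiber}: Let $E$ be the function field of $\SL_n$ over the given field, and let $g\in\SL_n(E)$ be the generic point. It has distinct eigenvalues, so $e(g)=1$. The generic fiber $X$ is an integral $E$-variety, because $\SL_n^d$ is integral and $w$ is dominant. Applying \ref{itemValues} over the large field $E((\tau))$ shows that the smooth locus $X^\circ$ of $X$ has a point over $E((\tau))$. The scheme of geometric components of $X^\circ$ is the spectrum of a finite field extension $E'$ of $E$, and this point embeds $E'$ in $E((\tau))$ over $E$. Since $E$ is algebraically closed in $E((\tau))$, we get $E'=E$. So $X^\circ$ is smooth and geometrically connected, and hence $X$ is geometrically integral.

\ref{itemFinite}: For fixed $n$, the assertion that every $g$ with $e(g)\leq n/N$ is a value of $w$ is a first order sentence about the field. If it failed for infinitely many $q$, then it would fail in a non-principal ultraproduct of the corresponding finite fields. Such an ultraproduct is pseudo algebraically closed \cite{Ax}, and hence large. This contradicts \ref{itemValues}.

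For the second statement, regard $w$ as a morphism over $\Z$ and put $\delta=n^2-1$. The points of $\SL_n$ over which the fiber is geometrically irreducible of dimension $(d-1)\delta$ form a constructible set. By \ref{itemFiber}, this set contains the generic point in each characteristic. It therefore contains all but $O(q^{\delta-1})$ points of $\SL_n(\F_q)$. By the Lang--Weil estimate \cite{LangWeil}, the fiber over each of these points has $q^{(d-1)\delta}(1+O(q^{-1/2}))$ rational points. All constants depend only on $w$ and $n$. Summing over $\SL_n(\F_q)$ gives the bound. This passage from the generic fiber to equidistribution is the one used in \cite{LST}.

\ref{itemSimple}: A regular semisimple element lifts to a regular semisimple element of the simply connected cover. It also has a $b$th root in its maximal torus, and any such root is regular. We may thus assume that $G$ is simply connected and that $b=1$. As $N\geq12$, the group $G$ is classical. Type $A$ is covered by \ref{itemValues}, and type $D$ by Proposition \ref{propSpin}.

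Types $B_m$ and $C_m$ are among the known cases \cite{GKP1,GKP2}, and we recall the argument. These root systems contain $m$ strongly orthogonal roots. They give a homomorphism $\SL_2^m\to G$ that maps the product of the diagonal tori onto a maximal torus. A regular element of this torus is the image of a tuple of non-central diagonal matrices. The function $\tr\circ\,w$ on $\SL_2^d$ is non-constant by Borel's theorem, and every invertible regular function on $\SL_2^d$ is constant. So every trace is attained, and each of these diagonal matrices is a value of $w$.
\end{proof}

\begin{remark}
Proper powers have to be excluded from \ref{itemValues}. A diagonal matrix in $\SL_n(\Q_p)$ with distinct entries, one of which is $p$, is not a $b$th power for any $b\geq2$.
\end{remark}

\appendix

\section{A factorization for matrices with small eigenspaces}\label{appendix}

Here we prove the factorization that was used in Proposition \ref{propSmall}. Let $K$ be an infinite field, let $V$ be a vector space of dimension $n$, and let $g\in\GL(V)$. We fix integers $\ell\geq2$ and $\kappa\geq2e(g)$, and we assume that $n\geq3\kappa\ell$.

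\begin{lemma}\label{lemChain}
There is a subspace $P\subseteq V$ of dimension $\kappa$ that generates $V$ under $g$, such that the sum of the spaces $P_a=g^aP$ for $0\leq a<2\ell$ is direct.
\end{lemma}

\begin{proof}
Consider two conditions on vectors $v_1,\dotsc,v_\kappa$: that they generate $V$ under $g$, and that the $g^av_i$ with $0\leq a<2\ell$ are linearly independent. Both conditions are Zariski open. Since $K$ is infinite, it suffices to satisfy each of them separately over the algebraic closure. The first can be satisfied because $\kappa\geq e(g)$.

For the second, we choose the vectors one at a time. Let $Y$ be the span of the $g^av_i$ chosen so far, so that $\dim Y\leq2\ell(\kappa-1)$. The next vector $v$ must satisfy $f(g)v\notin Y$ for each non-zero polynomial $f$ of degree less than $2\ell$. The kernel of $f(g)$ has dimension at most $(2\ell-1)e(g)$, and up to scalars $f$ varies in a family of dimension $2\ell-1$. So the excluded vectors form a set of dimension at most
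\[
2\ell(\kappa-1)+(2\ell-1)e(g)+2\ell-1<2\ell(\kappa+e(g))\leq n.\qedhere
\]
\end{proof}

Fix such a subspace $P$ and put $V_0=P_0\oplus\dotsb\oplus P_{\ell-1}$. Let $W_0\in\GL(V_0)$ agree with $g$ on $P_0,\dotsc,P_{\ell-2}$ and with $g^{1-\ell}$ on $P_{\ell-1}$.

\begin{prop}\label{propFactor}
There are a complement $V'$ to $V_0$, maps $B,B'\in\Hom(V',P)$ and $C\in\Hom(P,V')$, and a cyclic operator $W'\in\GL(V')$ such that
\[
g=U^+(B)\,U^-(C)\,U^+(B')\,(W_0\oplus W').
\]
\end{prop}

\begin{proof}
\emph{The complement:} The sum of the $P_a$ with $|a|<\ell$ is direct. So there is a linear map $\pi\colon V\to P$ that is the identity on $P$ and vanishes on $P_a$ for $0<|a|<\ell$. Put
\[
V'=\bigcap_{a=0}^{\ell-1}\ker(\pi g^{-a}).
\]
Then $V=V_0\oplus V'$. The maps $\pi g^{-a}$ with $0<a<\ell$ vanish on $g(P_{\ell-1}\oplus V')$, so this space is $P\oplus V'$.

\emph{The factorization:} The operator $\Sigma=g(W_0\oplus1)^{-1}$ is the identity on $P_1,\dotsc,P_{\ell-1}$, preserves $P\oplus V'$, and agrees with $g^\ell$ on $P$. Write its restriction to $P\oplus V'$ as
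\[
\begin{pmatrix}\alpha&\beta\\C&\gamma\end{pmatrix}.
\]
The map $C$ is injective because $P_\ell\cap V_0=0$. Hence there is a map $B\colon V'\to P$ with $BC=\alpha-1$. For any such $B$ we have
\[
\begin{pmatrix}\alpha&\beta\\C&\gamma\end{pmatrix}
=\begin{pmatrix}1&B\\0&1\end{pmatrix}\begin{pmatrix}1&0\\C&1\end{pmatrix}\begin{pmatrix}1&\beta-B\gamma\\0&W'\end{pmatrix},
\qquad W'=\gamma-C\beta+CB\gamma.
\]
This gives the required identity, with $B'=(\beta-B\gamma)(W')^{-1}$.

We record two consequences of the identity. First, $CP$ generates $V'$ under $W'$. Indeed, if $V''$ is the subspace that it generates, then $V_0\oplus V''$ contains $P$ and is stable under all four factors of $g$. Second,
\begin{equation}\label{eqTransverse}
CP\cap W'CP=0.
\end{equation}
To see this, note that $g^{\ell+1}p$ is congruent to $W'Cp$ modulo $V_0\oplus CP=P_0\oplus\dotsb\oplus P_\ell$, for every $p\in P$. The latter space meets $P_{\ell+1}$ trivially, since $\ell+1<2\ell$.

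\emph{Making $W'$ cyclic:} We are free to replace $B$ by $B+H$, for any $H\in\Hom(V'/CP,P)$. Since $HC=0$, this replaces $W'$ by
\[
W'_H=(1+CH)W'=(1-CH)^{-1}W'.
\]
Being cyclic is a Zariski open condition, so it suffices to find a suitable $H$ over the algebraic closure. For $\lambda\neq0$, the equation $W'_Hu=\lambda u$ reads
\[
(1-\lambda^{-1}W')u=CHu.
\]
Its solutions lie in the space $S_\lambda=\{u\in V'\mid(1-\lambda^{-1}W')u\in CP\}$. The subspace $CP+(W'-\lambda)V'$ is stable under $W'$, so it is all of $V'$. It follows that $\dim S_\lambda=\kappa$. By \eqref{eqTransverse} we have $S_\lambda\cap CP=0$, so the restriction of $H$ to $S_\lambda$ is arbitrary. The $\lambda$-eigenspace of $W'_H$ is the kernel of
\[
C^{-1}(1-\lambda^{-1}W')-H\colon S_\lambda\to P,
\]
which is a map between two spaces of dimension $\kappa$. Square matrices of corank at least two have codimension four. As $\lambda$ varies, the maps $H$ for which $W'_H$ fails to be cyclic therefore form a set of codimension at least three.
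\end{proof}

\end{document}
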